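# Balanced gluing data and $G_2$–instantons on generalised Kummer constructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Walpuski constructed $G_2$–instantons on Joyce's resolutions of $T^7/\Gamma$ by gluing infinitesimally rigid ASD instantons on ALE spaces to an acyclic flat connection. We treat arbitrary gluing data. The problem is governed by an explicit function on a finite-dimensional manifold: its stable critical sets yield $G_2$–instantons, and gluing data that are limits of $G_2$–instantons yield critical points, possibly at infinity. On manifolds with holonomy $G_2$ we obtain $G_2$–instantons from data violating both hypotheses, and we show that neither hypothesis can simply be omitted.

## 1 Introduction

A connection $A$ over a $G_2$–manifold $(Y,\phi)$ is a *$G_2$–instanton* if $F_A\wedge\psi=0$, where $\psi=*\phi$. Donaldson–Thomas [DT] proposed to count these connections. Walpuski [W1] constructed examples on Joyce's generalised Kummer constructions from an *acyclic* flat connection and *infinitesimally rigid* ASD instantons on ALE spaces. Platt [P1] extended this to Joyce–Karigiannis manifolds and, on a Kummer construction with Eguchi–Hanson fibres, weakened the second hypothesis to the rigidity of a Fueter section. Gutwein [G] treated singularities of codimension six in the presence of a symmetry. In these works the obstruction space, or its invariant part, vanishes. In this article we make neither hypothesis and compute the obstruction.

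We use the framework of [W1]. Let $Y_0=T^7/\Gamma$ be an admissible flat $G_2$–orbifold, so that each component $S_j=\mathbb R^3/\Lambda_j$ of its singular set has a neighbourhood modelled on $(T^3\times\mathbb C^2/G_j)/H_j$. Fix resolution data: ALE spaces $\pi_j\colon X_j\to\mathbb C^2/G_j$ with $H_j$–actions that preserve the product $G_2$–structure and make $\pi_j$ equivariant. Let $(Y_t,\phi_t)$ be Joyce's family of $G_2$–manifolds.

Let $G$ be a compact connected semi-simple Lie group and let $\theta$ be *any* flat connection on a $G$–bundle $E_0$ over $Y_0$. Denote by $H^0$ and $H^1$ the spaces of parallel $\mathfrak g_{E_0}$–valued $0$–forms and $1$–forms. Then $\theta$ is acyclic if and only if both vanish. Gluing data extending $\theta$ amount to a tuple $s=(A_j)$ of $\Lambda_j$–invariant framed ASD instantons on the $X_j$, asymptotic to $\theta$. These tuples form a manifold $M_\theta$.

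The leading term of $A_j$ at infinity determines a parallel Lie algebra valued $1$–form $\mu_j$ on $S_j$, its *moment* (Section 3). Let $\varrho_j$ be a radial bump function around $S_j$ with integral one over each normal slice. Set
$$J(s):=\sum_j\varrho_j\mu_j\in\Omega^1(Y_0,\mathfrak g_{E_0}),\qquad \kappa(a):=\tfrac12*([a\wedge a]\wedge\psi_0).$$
Let $L_\theta(\xi,a)=(d_\theta^*a,\ d_\theta\xi+\operatorname{curl}a)$, where $\operatorname{curl}a=*(d_\theta a\wedge\psi_0)$. Define the *potential* $\Phi\colon H^1\times M_\theta\to\mathbb R$ by
$$\Phi(a,s):=\begin{cases}\frac13\langle\kappa(a),a\rangle_{L^2}+\langle J(s),a\rangle_{L^2}&\text{if }H^1\ne0,\\[2pt] -\frac12\langle J(s),L_\theta^{-1}J(s)\rangle_{L^2}&\text{if }H^1=0.\end{cases}$$
We call $s$ *balanced* if $(a,s)$ is a critical point of $\Phi$ for some $a$.

A compact set $C$ of critical points is *stable* if, for each neighbourhood $U$ of $C$, every smooth function sufficiently $C^1$–close to $\Phi$ on $U$ has a critical point in $U$. Non-degenerate critical points are stable. So are compact Morse–Bott critical manifolds, because their Conley index is non-trivial [C]. Convergence to gluing data is defined in Definition 4.1. We say that $s$ *glues* if it is a limit of $G_2$–instantons over $(Y_{t_n},\phi_{t_n})$ with $t_n\to0$.

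**Theorem 1.1.** *Let $C$ be a stable critical set of $\Phi$. For every small $t$ there is a $G_2$–instanton $A_t$ over $(Y_t,\phi_t)$, and each sequence $t_n\to0$ has a subsequence along which $A_t$ converges to some $s$ with $(a,s)\in C$. If $H^0=0$ and $C$ is a non-degenerate critical point, then $A_t$ is acyclic.*

The underlying bundle is the one built in [W1, Proposition 6.4]. In particular, $p_1=-\sum_jk_j\,\mathrm{PD}[S_j]$ with $k_j=\frac1{8\pi^2}\int|F_{A_j}|^2$.

**Theorem 1.2.** *Suppose that $s$ glues. If $H^1=0$, then $s$ is balanced. If $H^1\neq0$, then there are $a_n\in H^1$ with*
$$\partial_a\Phi(a_n,s)\to0\quad\text{and}\quad\partial_s\Phi(a_n,s)=o(1+|a_n|).$$
*Moreover, $s$ is balanced unless some non-zero $a\in H^1$ satisfies*
$$\kappa(a)=0,\qquad\langle J(s),a\rangle=0,\qquad\partial_s\langle J(s),a\rangle=0.\tag{1.1}$$

The equation $\kappa(a)=0$ is equivalent to $[a\wedge a]=0$, so (1.1) can only occur if $\theta$ moves in a family of flat connections. Call $s$ *non-degenerate* if (1.1) has no non-zero solution and, at each critical point $(a,s)$, the kernel of the Hessian of $\Phi$ is tangent to the orbit of the stabiliser of $\theta$. Applying Theorem 1.1 to that orbit gives the following.

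**Corollary 1.3.** *Non-degenerate gluing data glue if and only if they are balanced.*

One might hope that all gluing data glue when the holonomy is $G_2$. This is false.

**Theorem 1.4.** *On generalised Kummer constructions with holonomy $G_2$ there are $\mathrm{SO}(3)$ gluing data of each of the following kinds:*

1. *$H^0=0$ and all $A_j$ are infinitesimally rigid, but the data do not glue;*
2. *$\theta$ is acyclic, but the data do not glue;*
3. *$\theta$ is not acyclic and every $A_j$ has a moduli space of arbitrarily large dimension, yet the data glue to acyclic $G_2$–instantons.*

**Remark 1.5.** Under the hypotheses of [W1, Theorem 1.1], $(0,s)$ is an isolated point of $H^1\times M_\theta$, hence a non-degenerate critical point. That theorem is therefore a special case of Theorem 1.1. More generally, if $H^1=0$, then every compact component of $M_\theta$ yields $G_2$–instantons, since $\Phi$ attains a maximum there.

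**Remark 1.6.** Our results do not decide whether critical points outside stable sets glue. Theorem 1.2 concerns instantons close to the gluing data, and does not exclude others on the same bundle.

The proof of Theorem 1.1 is a Lyapunov–Schmidt reduction of the Chern–Simons functional. Balancing conditions are familiar from Taubes [T] and Arezzo–Pacard [AP], and a variational argument for associative submanifolds appears in Dwivedi–Platt–Walpuski [DPW]. The equation $\partial_a\Phi=0$ is a $G_2$ analogue of Kronheimer's moment map equation [K]. The idea of weighting the fibrewise kernel separately comes from [W2] and [P1].

Sections 2 and 3 contain the facts we need about $\phi_t$ and about ASD instantons. Sections 4 and 5 introduce the approximate solutions and the linear theory. Theorems 1.2, 1.1 and 1.4 are proved in Sections 6, 7 and 8, respectively.

## 2 The torsion-free $G_2$–structure

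Equip $Z_j:=(T^3\times X_j)/H_j$ with the metric $g_{T^3}+t^2g_{X_j}$, and set $r:=t|\pi_j|$ and $w:=t+r$. Joyce's approximate solution consists of a closed $G_2$–structure $\tilde\phi$, with metric $\tilde g$, and a closed $4$–form $\tilde\psi$. After rescaling $Y_0$ once and for all, $Y_t$ contains the *tubes* $\{r<5\}\subset Z_j$, and on them
$$\tilde\phi=dx^{123}+\sum dx^i\wedge\omega_i,\qquad\tilde\psi=\mathrm{vol}_{X_j}+dx^{23}\wedge\omega_1+dx^{31}\wedge\omega_2+dx^{12}\wedge\omega_3.$$
Here the $\omega_i$ are Kähler forms of $t^2g_{X_j}$, with the sign of $\omega_3$ in [W1] absorbed. Outside the tubes put $r=5$. The region $\{r\ge t\}$ is a subset of $Y_0$. There $\tilde g,\tilde\phi,\tilde\psi$ differ from their flat counterparts by $O(t^4w^{-4})$, and each derivative costs a factor $w^{-1}$.

All metric operations on $Y_t$ refer to $\tilde g$, and $\|\cdot\|$ is the $L^2$ norm. Constants in $\lesssim$ and $O(\cdot)$ are independent of $t$ and locally uniform in $s$. On $Z_j$ we compute on the cover $T^3\times X_j$. Directions along $T^3$ are *horizontal*, those along $X_j$ are *vertical*, and $\partial$ is the horizontal covariant derivative. A form has type $(p,q)$ if it has $p$ horizontal and $q$ vertical factors.

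Balls whose radius is a small multiple of $w$ have uniformly bounded geometry after rescaling [W1, Proposition 4.12]. With $\ell:=|\log t|^{1/2}$, the integral $\int_{Y_t}w^{-p}$ is $O(1)$, $O(\ell^2)$ or $O(t^{4-p})$ according as $p<4$, $p=4$ or $p>4$. Fix a non-increasing cut-off $\chi=\chi(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Set
$$\chi_1:=\chi(r/2),\qquad\lambda:=1-\chi(r/t),\qquad\nu:=(t/w)^\delta+w^\delta\quad(\delta>0).$$
The Green's function of $X_j$ is $O(d^{-2})$, so the potential of $\nu w^{-2}1_{r\le1}$ is uniformly bounded. By the maximum principle, a function $f\geq 0$ on $\{r\le1\}$ satisfies
$$\Delta f\le\nu w^{-2}\ \Longrightarrow\ f\lesssim1+\sup_{r=1}f.\tag{2.1}$$

The form $\vartheta:=\tilde\phi-*\tilde\psi$ vanishes on the tubes and is $O(t^4)$ with all derivatives.

**Theorem 2.1** (Joyce [J, Theorem 11.6.1 and its proof in Sections 11.6–11.8]). *The form $\sigma:=\phi_t-\tilde\phi$ is exact and satisfies $\|\sigma\|\lesssim t^4$, $\|\sigma\|_{L^\infty}\lesssim t^{1/2}$ and*
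$$d^*\sigma=d^*\big((1+f)\vartheta+q(\sigma)\big).\tag{2.2}$$
*Here $f$ is a fixed multiple of $\langle\sigma,\tilde\phi\rangle$, and $q$ is a universal smooth $G_2$–equivariant map vanishing to second order at $0$.*

Platt [P2] improved the $L^\infty$ bound to $t^{5/2}$ for Eguchi–Hanson fibres. We need a different refinement, valid for all $G_j$.

**Proposition 2.2.** *The form $\Psi:=\psi_t-\tilde\psi$ satisfies $|\nabla^m\partial^l\Psi|\lesssim t^4w^{-2-m}$ for all $l,m$. On the tubes, $|\partial^l\Psi^{3,1}|\lesssim t^4$.*

*Proof.* **Step 1.** On each rescaled ball, $d\sigma=0$ and (2.2) form a quasilinear elliptic system whose leading coefficients are close to those of $d+d^*$. The $L^p$ and Schauder estimates bound all rescaled derivatives of $\sigma$. We may then read the system as a linear one and sum its interior $L^2$ estimates. This gives $\|w^m\nabla^m\sigma\|\lesssim t^4$, which proves the proposition on $\{r\ge1\}$.

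**Step 2.** On $T^3\times X_j$ we have $d(\chi_1\sigma)=0$ and $d^*(\chi_1\sigma)=d^*(\chi_1q(\sigma))$, up to terms supported in $\{2\le r\le4\}$ that are $O(t^4)$ with all derivatives. On the non-zero Fourier modes along $T^3$ the Hodge Laplacian is uniformly positive, and $d\Delta^{-1}d^*$ is an orthogonal projection. Hence, for $l\ge1$,
$$\|\chi_1\partial^l\sigma\|\le\|\chi_1\partial^lq(\sigma)\|+O(t^4).$$
Moser's inequality on each torus $T^3\times\{y\}$ bounds the first term on the right by a constant times $\|\sigma\|_{L^\infty}\|\chi_1\partial^l\sigma\|$. Thus $\|\chi_1\partial^l\sigma\|\lesssim t^4$.

Let $B\subset X_j$ be a ball of radius comparable to $w$, and rescale only this factor of $T^3\times B$ to unit size. The pure derivatives of $\sigma$ in either factor then have $L^2$ norm $O(t^4w^{-2})$. By interpolation so do the mixed ones, in the interior. Sobolev embedding gives $|\nabla^m\partial^l\sigma|\lesssim t^4w^{-2-m}$, and hence the first assertion.

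**Step 3.** Let $\sigma'$ be the part of $\sigma$ orthogonal to $T^*T^3\otimes\Lambda^-T^*X_j$. Since $X_j$ is hyperkähler, the Hodge Laplacian equals $\nabla^*\nabla$ on such forms. By (2.2) and Step 2, $\nabla^*\nabla\partial^l\sigma'=O(t^8w^{-6})$. Kato's inequality and (2.1) with $\delta=4$ give $|\partial^l\sigma'|\lesssim t^4$. The linearisation of $\phi\mapsto*_\phi\phi$ sends $\sigma-\sigma'$ to a form of type $(2,2)$, and the remainder is $O(t^8w^{-4})=O(t^4)$, as are its $\partial$–derivatives. ∎

## 3 Moments of ASD instantons on ALE spaces

In this section $X_j$ has unit scale and $R:=|\pi_j|$. Let $M_j$ be the moduli space of framed ASD instantons asymptotic to $\theta$. We use the following facts from [N] and [W1, Section 5].

- $M_j$ is a hyperkähler manifold, with smooth local slices in the weighted spaces of any rate in $(-3,-1)$.
- Its tangent space at $A$ is the $L^2$ kernel of $\delta_A=(d_A^*,d_A^+)$, denoted $\ker\delta_A$.
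- Every decaying solution of $\delta_AV=0$ satisfies $\nabla^mV=O(R^{-3-m})$.

The group $\Lambda_j$ acts on $M_j$ through a compact group of isometries. The based gauge group acts freely, so a fixed point is an instanton together with a compatible lift of the $\Lambda_j$–action, as in [W1, Definition 6.2]. Thus
$$M_\theta=\prod_jM_j^{\Lambda_j},\qquad T_sM_\theta=\bigoplus_j(\ker\delta_{A_j})^{\Lambda_j}.$$

**Proposition 3.1.** *Each point of $M_j$ has a representative $A$ with $i(\partial_R)(A-\theta)=0$ on $\{R\ge1\}$, unique up to gauge transformations that are trivial there. With $\omega_i^0$ the flat Kähler forms, there are $\mu_{j,i}\in\mathfrak g^{G_j}$ such that*
$$A-\theta=-\frac{|G_j|}{2\pi^2R^3}\sum_{i=1}^3\mu_{j,i}\,i(\partial_R)\omega^0_i+O(R^{-4}).\tag{3.1}$$
*Locally these representatives can be chosen to depend smoothly on the point, and invariantly over $M_j^{\Lambda_j}$. The expansion may be differentiated in all variables.*

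*Proof.* Start from a slice of rate $-11/4$ and apply radial parallel transport from infinity. This preserves the rate, the smooth dependence and the invariance. With $\tau=\log R$, the form $a=A-\theta$ becomes a path of $1$–forms on $S^3$ satisfying
$$a=O(e^{-7\tau/4}),\qquad\partial_\tau a+*da=O(e^{-7\tau/2}).$$
The eigenvalues of $*d$ are $0,\pm2,\pm3,\dots$. The eigenspace for $2$ is spanned by the forms $i(\partial_R)\omega_i^0$. Integrating on each spectral subspace gives $a=e^{-2\tau}a_2+O(e^{-3\tau})$ with $a_2$ in this eigenspace. The same argument applies to derivatives. ∎

The *moment* is $\mu_j:=\sum_i\mu_{j,i}\,dx^i$. It descends to $S_j$ if the instanton is $\Lambda_j$–invariant. The next result is known for $\mathbb R^4$; compare [M].

**Proposition 3.2.** *Up to a constant factor, $\mu_j$ is a hyperkähler moment map for the action of $\mathfrak g^{G_j}$ on $M_j$ by change of framing.*

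*Proof.* For $\xi\in\mathfrak g^{G_j}$ let $\tilde\xi$ solve $d_A^*d_A\tilde\xi=0$ with limit $\xi$ at infinity. The action is generated by $d_A\tilde\xi\in\ker\delta_A$. If $\dot A$ is a variation of $A$, then $\langle d_A\dot A,\tilde\xi\rangle\wedge\omega_i=0$. Stokes' theorem and (3.1) give
$$\langle\dot\mu_{j,i},\xi\rangle=\int_{X_j}\langle\dot A\wedge d_A\tilde\xi\rangle\wedge\omega_i.$$
The right-hand side is the $i$-th Kähler form of $M_j$. ∎

## 4 Approximate solutions

For $s\in M_\theta$ use the representatives of Proposition 3.1. Define $\tilde A=\tilde A_t(s)$ to be $A_j$ on $\{r\le1\}$ and $\theta+\chi(A_j-\theta)$ on $\{r\ge t\}$. Then $\tilde A-\theta=O(t^2w^{-3})$, and $F_{\tilde A}=O(t^2w^{-4})$ is vertical. The derivative $\dot A$ of $\tilde A$ along a unit vector $\dot s$ is vertical and $O(t^2w^{-3})$. For any connection put
$$e(A):=*(F_A\wedge\psi_t).$$
The Bianchi identity gives $d_A^*e(A)=0$.

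In the definition of $J$ we take $\varrho_j=-|G_j|\chi'/(2\pi^2r^3)$. The form $J$ is coclosed. The self-dual part of $dr\wedge i(\partial_r)\omega_i^0$ is $\frac12\omega_i^0$, so (3.1) gives
$$*(F_{\tilde A}\wedge\tilde\psi)=t^2J+O(t^3),\quad\text{with support in }\{1\le r\le2\}.\tag{4.1}$$
Write $h$ and $v$ for horizontal and vertical parts. By Proposition 2.2,
$$*(F_{\tilde A}\wedge\Psi)^h=O(t^6w^{-6}),\qquad*(F_{\tilde A}\wedge\Psi)^v=O(t^6w^{-4}).\tag{4.2}$$
These estimates persist under $\partial$ and under differentiation in $s$.

**Definition 4.1.** Connections over $Y_{t_n}$, with $t_n\to0$, *converge to $s$* if they are isomorphic to $\tilde A_{t_n}(s)+c_n$ and, for some $\delta\in(0,1)$,
$$\sup\ \nu^{-1}w^{1+m}|\nabla^mc_n|\to0\qquad(m=0,1,2).$$

Since $\nu\ge t^{\delta/2}$, it is enough that $w^{1+m}|\nabla^mc_n|$ be bounded by a positive power of $t_n$. This is the case for the instantons of [W1].

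**Proposition 4.2.** *Let $|c|\lesssim w^{-1}$, and let $\alpha\in\Omega^1(Y_0,\mathfrak g_{E_0})$ be fixed. Then, with the inner products on the right taken over $Y_0$,*
$$\langle e(\tilde A+c),\lambda\alpha\rangle=t^2\langle J,\alpha\rangle+\langle\lambda c,\operatorname{curl}\alpha\rangle+\langle\lambda\kappa(c),\alpha\rangle+O\Big(t^3+\int t^2w^{-3}|c|\Big),\tag{4.3}$$
$$\langle e(\tilde A+c),\dot A\rangle=t^2\langle\dot J,c\rangle+O\Big(t^5+t^3\!\!\int_{1\le r\le2}\!|c|+\int_{r\le2}\big(t^6w^{-6}+t^2w^{-3}|c|\big)|c^h|\Big).\tag{4.4}$$
*Suppose that $s$, $\alpha$ and $c$ depend on a parameter, with $s'$ and $\alpha'$ bounded. The derivatives of the two error terms obey the same bounds after adding, respectively, $\int t^2w^{-3}|c'|$ and*
$$t^3\!\!\int_{1\le r\le2}\!|c'|+\int_{r\le2}\big(t^6w^{-6}+t^2w^{-3}|c|\big)|c'^h|+\big(t^6w^{-4}+t^2w^{-3}|c^h|\big)|c'|.\tag{4.5}$$

*Proof.* Since $d\psi_t=0$, every $1$–form $\beta$ satisfies
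$$\langle e(\tilde A+c),\beta\rangle=\langle e(\tilde A),\beta\rangle+\langle c,*(d_{\tilde A}\beta\wedge\psi_t)\rangle+\tfrac12\int\langle\beta\wedge[c\wedge c]\rangle\wedge\psi_t.$$
For $\beta=\lambda\alpha$ use (4.1), (4.2) and $*(d_{\tilde A}(\lambda\alpha)\wedge\psi_t)=\lambda\operatorname{curl}\alpha+O(t^2w^{-3})$.

For $\beta=\dot A$ the first term involves only $e(\tilde A)^v$, so it is $O(t^5)$. The second is controlled by the $s$–derivatives of (4.1) and (4.2). In the third, $[c^v\wedge c^v]$ pairs only with $\Psi^{3,1}=O(t^4)$. The last assertion follows from the Leibniz rule. ∎

## 5 The linearised operator

For $\underline b=(\xi,b)$ set
$$L\underline b:=\big(d_{\tilde A}^*b,\ d_{\tilde A}\xi+*(d_{\tilde A}b\wedge\tilde\psi)\big).$$
This operator is elliptic and formally self-adjoint. Let $L_j$ be the corresponding operator for $A_j$ on $Z_j$. There we write $\underline b=u+v$, with *even* part $u=(\xi,b^h)$ and *odd* part $v=b^v$.

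As in [W1, Proposition 7.1], $L_j$ is a sum of two anticommuting operators. One is horizontal, preserves parity and squares to $\partial^*\partial$. The other is the vertical operator $D=\delta_{A_j}\oplus\delta_{A_j}^*$, which reverses parity. On even sections $L_j^2=\nabla^*\nabla$. Together with Hardy's inequality on $X_j$ this gives
$$\|L_j\underline b\|^2=\|\partial\underline b\|^2+\|D\underline b\|^2,\qquad\langle L_j\underline b,L_ju\rangle=\|\nabla u\|^2\gtrsim\|u/w\|^2.\tag{5.1}$$

Let $P$ be the fibrewise $L^2$ projection to $\ker\delta_{A_j}$. Write $P=P_0+P_1$, where $P_0$ projects to the $\partial$–parallel sections. These projections commute with $L_j$. The Poincaré inequality on $S_j$ gives
$$\|P_1\underline b\|\lesssim\|P_1L_j\underline b\|.\tag{5.2}$$

**Lemma 5.1.** *If $\underline b$ is supported in $\{r\le2\}$, then on each fibre $X_j$*
$$\|\underline b\|\lesssim\|D\underline b\|+\|P\underline b\|,\qquad\|\underline b/w\|\lesssim\ell\|D\underline b\|+t^{-1}\|P\underline b\|,\qquad\|P\underline b\|\lesssim t\ell\|\underline b/w\|.$$

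*Proof.* Each $V\in\ker\delta_{A_j}$ satisfies $|V|\lesssim tw^{-3}\|V\|$. This gives the third inequality.

Complete $C_c^\infty$ in the norm $\|\nabla\cdot\|$. On this space the curvature term in the Weitzenböck formula for $D$ is compact, so $D$ has closed range. Elements of its kernel decay and therefore lie in $\ker\delta_{A_j}$. Hence some $V\in\ker\delta_{A_j}$ satisfies the scale-invariant estimate $\|(\underline b-V)/w\|\lesssim\|D\underline b\|$. Now
$$\tfrac12\|V\|^2\le\int_{r\le2}|V|^2=\langle\underline b,V\rangle-\int_{r\le2}\langle\underline b-V,V\rangle\lesssim\|V\|\big(\|P\underline b\|+t\ell\|D\underline b\|\big).$$
The first two inequalities follow. ∎

Define
$$\|f\|_0:=\sum_{m\le8}\|w^m\nabla^mf\|+\sum_{l+m\le8}\|w^m\nabla^m\partial^lf\|_{L^2(r<3)},\qquad\|f\|_*:=\|f\|_0+t^{-1}\sum_{l\le8}\|\partial^lP_1(\chi f)\|.$$
Let $\|f\|_1$ be the sum of $\|\nabla f\|_0$ and the expression for $\|f\|_0$ with $w^{m-1}$ in place of $w^m$. Sobolev embedding, as in the proof of Proposition 2.2, gives for $l+m\le4$
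$$w^m|\nabla^m\partial^lf|\lesssim\min\{w^{-2}\|f\|_0,\ w^{-1}\|f\|_1\}.\tag{5.3}$$
From this and Lemma 5.1,
$$\|ff'\|_0\lesssim\|f\|_1\|f'\|_1,\qquad\|f\|_*\lesssim\min\{t^{-1}\|f\|_0,\ \ell\|f\|_1\}.\tag{5.4}$$

The approximate kernel is $\mathcal H=\mathcal H^0\oplus\mathcal H^1$, where
$$\mathcal H^0:=\lambda H^0,\qquad\mathcal H^1:=\lambda H^1\oplus\chi\,T_sM_\theta.$$
The summands are orthogonal up to $O(t)$. On $\lambda(H^0\oplus H^1)$ we have $|Lh|\lesssim t^2w^{-3}\|h\|$, while $L(\chi V)$ is $O(t\|V\|)$ and supported in $\{1\le r\le2\}$. Hence every $h\in\mathcal H$ satisfies
$$\|h\|_*\lesssim\|h\|,\qquad\|h\|_1\lesssim t^{-1}\|h\|,\qquad\|Lh\|_0\lesssim t\|h\|.\tag{5.5}$$

**Proposition 5.2.** *For small $t$, every $f$ can be written uniquely as $f=L\underline b+h$ with $\underline b\perp\mathcal H$ and $h\in\mathcal H$. Moreover,*
$$\|\underline b\|_0+\|h\|_0\lesssim\|f\|_0,\qquad\|\underline b\|_1\lesssim\ell\|f\|_*.$$

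*Proof.* Let $\underline b\perp\mathcal H$. Then $P_0(\chi\underline b)=0$. Lemma 5.1, (5.1) and (5.2), applied to $\chi\underline b$, give
$$\|\underline b\|\lesssim\|L\underline b\|+\|\underline b\|_{L^2(r\ge1)}.$$
We claim that the last term can be dropped. Otherwise there are $t_n\to0$ and $\underline b_n\perp\mathcal H$ with $\|\underline b_n\|=1$ and $\|L\underline b_n\|\to0$. A subsequence converges locally on the regular part of $Y_0$ to a non-zero $L^2$ solution of $L_\theta\underline b=0$ orthogonal to $H^0\oplus H^1$. The singular set has codimension four, so the equation holds across it. But $\ker L_\theta=H^0\oplus H^1$, a contradiction.

By (5.5), $\|h\|^2=\langle f,h\rangle-\langle\underline b,Lh\rangle\lesssim(\|f\|+t\|\underline b\|)\|h\|$. Thus $\|\underline b\|+\|h\|\lesssim\|f\|$. Since $L$ has index zero, the decomposition exists and is unique.

Interior estimates bound the $W^{9,2}$ norm of $\underline b$ on $\{r\ge\frac12\}$ by a multiple of $\|f\|_0$. Therefore $L_j(\chi\underline b)=\chi(f-h)+f_1$, where $f_1$ is supported in $\{1\le r\le2\}$ and $\|f_1\|_0\lesssim\|f\|_0$. Because of its support, $\|\partial^lPf_1\|\lesssim t\|f\|_0$. Applying Lemma 5.1, (5.1) and (5.2) to $\partial^l(\chi\underline b)$ for $l\le8$ yields
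$$\|\chi\partial^l\underline b\|\lesssim\|f\|_0,\qquad\|\chi\partial^l\underline b/w\|\lesssim\ell\|f\|_*.$$
Elliptic estimates for $\partial^l\underline b$ on rescaled balls control the remaining derivatives. ∎

We record two consequences. First, by Hardy's inequality,
$$\|\xi/w\|\lesssim\|d_{\tilde A}\xi\|\qquad\text{for }\xi\perp\mathcal H^0.\tag{5.6}$$
Second, call a linear operator $N$ *negligible* if $\|N\underline b\|_0\lesssim t\|\underline b\|_0+\ell t^2\|\underline b\|_1$. For $\underline b\perp\mathcal H$ and $h\in\mathcal H$ we then have $\|N\underline b\|_0\lesssim\ell^2t\|L\underline b+h\|_0$, and so
$$\|\underline b\|_0+\|L\underline b\|_0\lesssim\|(L+N)\underline b+h\|_0.\tag{5.7}$$

## 6 Obstructions to gluing

Fix $\delta\in(0,1)$. Let $\varepsilon$ be small, with $t\le\varepsilon$. Denote by $\Pi$ the $L^2$ projection to $H^1$, and extend $L_\theta^{-1}$ by zero on $\ker L_\theta$. Theorem 1.2 rests on the following two results.

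**Proposition 6.1.** *If $w^{1+m}|\nabla^mc|\le\varepsilon\nu$ for $m\le2$, then $\tilde A+c$ is gauge equivalent to a connection, again written $\tilde A+c$, with*
$$|c|\lesssim\varepsilon\nu w^{-1},\qquad|\nabla c|\lesssim\varepsilon w^{-2},\qquad|d_{\tilde A}^*c|\lesssim\varepsilon t^2.\tag{6.1}$$

**Proposition 6.2.** *Let $A=\tilde A+c$ be a $G_2$–instanton satisfying (6.1). Set $a:=t^{-1}\Pi(\lambda c)$ and $\mathsf m:=t|a|+t^2$. Then $\mathsf m\lesssim\varepsilon$ and:*

1. *$c=\lambda(ta-t^2L_\theta^{-1}J)+O(\varepsilon t^2w^{-3})$;*
2. *$\kappa(a)+\Pi J=O(\varepsilon)$;*
3. *on $\{r\le2\}$ we have $|c^h|\lesssim\mathsf m+|u|$, where $\|u/w\|\lesssim t\mathsf m$.*

*Proof of Theorem 1.2, assuming these propositions.* Apply them along the sequence, with $\varepsilon\to0$. By (1) and (3), the error term in (4.4) is bounded by a multiple of
$$t^5+t^3\mathsf m+\mathsf m(t^4+t^2\mathsf m+\varepsilon t^2)+t\mathsf m(t^3+\ell t^2\mathsf m+\varepsilon t)\lesssim\varepsilon t^2\mathsf m.$$
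Since $e(A)=0$, it follows that $\langle\dot J,c\rangle=O(\varepsilon\mathsf m)$. By (1),
$$\langle\dot J,a\rangle-t\langle\dot J,L_\theta^{-1}J\rangle=O\big(\varepsilon(|a|+t)\big).$$
If $H^1=0$, this says $d\Phi(s)=0$. Otherwise, together with (2), it provides the sequence $(a_n)$. If this has a bounded subsequence, then $s$ is balanced.

Suppose that $|a_n|\to\infty$ and $a_n/|a_n|\to a$. The first and third equations of (1.1) are immediate. Let $Q(a):=\langle\kappa(a),a\rangle$, a homogeneous cubic with gradient $3\kappa$. Łojasiewicz's inequality gives $|Q|\lesssim|\kappa|^{p}$ on the unit sphere for some $p>1$. Since $\kappa(a_n)$ is bounded, $|Q(a_n)|/|a_n|\lesssim|a_n|^{2-2p}\to0$. By (2), $Q(a_n)/|a_n|\to-\langle J,a\rangle$, so $\langle J,a\rangle=0$. ∎

The operators $K=L_\theta^{-1}$ and $K=d_\theta\Delta_\theta^{-1}$ have integral kernels of size $O(d^{-6})$ on $T^7$. Integration along the singular set reduces such a kernel to convolution with $|y|^{-3}$ on $\mathbb R^4$. Since $1<2\pm\delta<4$ and $\int\nu w^{-4}\lesssim1$, we obtain
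$$|f|\le\nu w^{-2}\Rightarrow|Kf|\lesssim\nu w^{-1},\qquad|f|\le\nu w^{-4}\Rightarrow|Kf|\lesssim w^{-3}.\tag{6.2}$$

*Proof of Proposition 6.1.* Let $C^{k,1/2}_{\beta,t}$ be the scale-invariant Hölder spaces with weight $w^\beta$ of [W1, Section 6]. Put
$$[\xi]_2:=\|\xi\|_{C^{2,1/2}_{0,t}}+\sup\nu^{-1}w|\nabla\xi|,\qquad[f]_0:=\|f\|_{C^{0,1/2}_{-2,t}}+\sup\nu^{-1}w^2|f|.$$
Suppose that $[f]_0\le1$, so that $\|wf\|\lesssim1$. By (5.6) we can solve $\Delta_{\tilde A}\xi=f+k$ with $\xi\perp\mathcal H^0$, $k\in\mathcal H^0$ and $\|\xi/w\|+\|k\|\lesssim1$. Interior estimates bound $\xi$ on $\{r\ge1\}$, and (2.1) bounds it everywhere. Schauder estimates then bound its $C^{2,1/2}_{0,t}$ norm. It follows that $|\Delta_\theta(\lambda\xi)|\lesssim\nu w^{-2}$, and (6.2) gives $[\xi]_2\lesssim1$.

The gauge transformation $\exp\xi$ changes $c$ into
$$c_\xi=B(\xi)d_{\tilde A}\xi+e^{-\operatorname{ad}\xi}c,\qquad B(\xi)=\frac{1-e^{-\operatorname{ad}\xi}}{\operatorname{ad}\xi}.$$
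Thus $d_{\tilde A}^*c_\xi=B(\xi)(\Delta_{\tilde A}\xi+N(\xi))$, where $N(\xi)$ is a combination of $d_{\tilde A}^*c$, $\nabla\xi\otimes c$ and $\nabla\xi\otimes\nabla\xi$ with coefficients smooth in $\xi$. The contraction principle gives $\xi$ with $[\xi]_2\lesssim\varepsilon$ and $d_{\tilde A}^*c_\xi=B(\xi)k$ for some $k\in\mathcal H^0$. Finally,
$$\|k\|^2\lesssim\langle B(\xi)k,k\rangle=\langle c_\xi,d_{\tilde A}k\rangle\lesssim\varepsilon t^2\|k\|\int\nu w^{-4},$$
so $|k|\lesssim\varepsilon t^2$. ∎

*Proof of Proposition 6.2.* **Step 1: proof of (1) and (2).** Regard $\beta:=\lambda c$ as a form on $Y_0$. Then $t|a|\lesssim\|\beta\|_{L^1}\lesssim\varepsilon$. By $e(A)=0$, (4.1), (4.2) and (6.1),
$$L_\theta\beta+\kappa(\beta)=-t^2J+f,\qquad|f|\lesssim\varepsilon t^2\nu w^{-4}.\tag{6.3}$$
Write $\beta=ta-t^2L_\theta^{-1}J+\beta_1$ and let $n:=\sup t^{-2}w^3|\beta_1|$. Then
$$|\kappa(\beta)-\kappa(ta)|\lesssim\varepsilon(1+n)t^2\nu w^{-4}.$$
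The form $\kappa(ta)$ is parallel, so $L_\theta^{-1}$ annihilates it. By (6.2), $n\lesssim\varepsilon(1+n)$. This proves (1).

Now apply $\Pi$ to (6.3). The cross term between $ta$ and $\beta-ta$ drops out, because $\beta-ta$ is orthogonal to all parallel forms. Both $\|f\|_{L^1}$ and $\|\beta-ta\|^2$ are $O(\varepsilon t^2)$. This proves (2).

**Step 2: localisation to $Z_j$.** We now use $\kappa$ for the product structure on $Z_j$. Let
$$\hat b:=\chi_1(A-A_j-t\lambda a)=O(t^2+\varepsilon t^2w^{-3}).$$
By (2), $\kappa(a)$ is bounded. Hence the instanton equation and the gauge condition give
$$L_j\hat b+\kappa(\hat b)+\chi*(F_A\wedge\Psi)=f_0+O(\mathsf m t^2w^{-3}),\qquad|f_0|\lesssim t^2,$$
with all terms supported in $\{r\le4\}$.

Let $\underline c_1$ be the convolution of the lift of $\lambda f_0$ with the fundamental solution of the flat operator on $\mathbb R^7$. Then $|\underline c_1|\lesssim t^2(1+r)^{-3}$, and $\nabla\underline c_1$ is $O(t^2)$ in $L^2\cap L^4$. It follows that $\|L_j(\lambda\underline c_1)-f_0\|\lesssim t^3$.

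Split $\hat b-\lambda\underline c_1=u+v$ into even and odd parts. Both are $O(\varepsilon/w)$. Put $\mathsf N:=\|\nabla u\|+\|\partial v\|$. On $\{r\le2\}$ the components of $F_A$ other than $F_A^{0,2}$ have $L^2$ norm $O(\mathsf N+\mathsf m)$, and $|F_A|\lesssim w^{-2}$. By Proposition 2.2 and Hardy's inequality,
$$L_j(u+v)=-\Xi+f_1,\qquad\Xi:=\kappa(v)+\chi*(F_A^{0,2}\wedge\Psi^{2,2}),\qquad\|f_1\|\lesssim t\mathsf m+\varepsilon\mathsf N.\tag{6.4}$$

**Step 3: proof of (3).** The form $\Xi$ is even. The odd part of (6.4) therefore gives $\|\partial v\|\lesssim\|\nabla u\|+\|f_1\|$. For the same reason only horizontal derivatives of $u$ occur in $\langle\Xi,L_ju\rangle$. Move them onto $\Xi$ by integration by parts. Three terms arise.

- We have $|\partial\kappa(v)|\lesssim\varepsilon w^{-1}|\partial v|$. This contributes $O(\varepsilon\mathsf N\|\nabla u\|)$.
- We have $|F_A\wedge\partial\Psi|\lesssim t^4w^{-4}$. This contributes $O(t^3\|\nabla u\|)$.
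- The form $\partial F_A^{0,2}$ is the vertical covariant exterior derivative of $\partial(A-A_j)^v$, and the latter has $L^2$ norm $O(\mathsf N+t^2)$. After a vertical integration by parts this contributes $O(t^2(\mathsf N+t^2)\|\nabla u\|)$.

By (5.1), $\|\nabla u\|\lesssim t\mathsf m+\varepsilon\mathsf N$. Hence $\mathsf N\lesssim t\mathsf m$, and (3) follows from Hardy's inequality. ∎

## 7 Deforming balanced gluing data

Let $p=(a,s)$ range over a compact neighbourhood of $C$, and set $A_p:=\tilde A(s)+t\lambda a$. Put $k=3$ if $H^1\ne0$ and $k=4$ otherwise. The constructions below commute with the residual gauge transformations of Proposition 3.1, so we may work with local families of representatives.

**Proposition 7.1.** *For small $t$ there is $\underline b=(\xi,b)\perp\mathcal H$, depending smoothly on $p$, such that $A=A(p):=A_p+b$ satisfies*
$$d_{\tilde A}^*b\in\mathcal H^0,\qquad h:=e(A)+d_A\xi\in\mathcal H^1.\tag{7.1}$$
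*Moreover, $\|\underline b\|_0\lesssim t^2$ and $\|\underline b\|_1\lesssim\ell t^2$. The derivative along a unit vector $p'$ satisfies $\|\underline b'\|_0+\|L\underline b'\|_0\lesssim\ell t^2$.*

*Proof.* The form $*(F_{A_p}\wedge\tilde\psi)$ is $O(t^2+t^3w^{-3})$ and is $\partial$–parallel on the tubes. The form $*(F_{A_p}\wedge\Psi)$ has $\|\cdot\|_0$ norm $O(t^2)$, and its vertical part is $O(t^4)$ in $L^2$ with all $\partial$–derivatives. Therefore $\|e(A_p)\|_*\lesssim t^2$.

Condition (7.1) reads
$$e(A_p)+L\underline b+N_1\underline b+N_2(\underline b,\underline b)\in\mathcal H.$$
Here $N_1\underline b$ consists of $*(d_{\tilde A}b\wedge\Psi)$ and brackets with $t\lambda a$, while $N_2$ is a pointwise bilinear map. By Proposition 2.2 and (5.4), $N_1$ is negligible and
$$\|N_1\underline b\|_*\lesssim\ell t\|\underline b\|_1,\qquad\|N_2(\underline b_1,\underline b_2)\|_*\lesssim t^{-1}\|\underline b_1\|_1\|\underline b_2\|_1.$$
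By Proposition 5.2, this is a fixed point problem on a ball $\|\underline b\|_1\lesssim\ell t^2$, with Lipschitz constant $O(\ell^2t)$. Its solution is smooth and depends smoothly on $p$. The same proposition bounds $\|\underline b\|_0$ and the remainder in $\mathcal H$ by $O(t^2)$.

Differentiate the equation in $p$. Its linearisation is $L+N$ with $N$ negligible. Its explicit dependence on $p$, including that of $\mathcal H$, contributes $O(t^2+\|\underline b\|_1)$ in $\|\cdot\|_0$. Differentiating $\underline b\perp\mathcal H$ shows that the $\mathcal H$–component of $\underline b'$ has $L^2$ norm $O(t^2)$. Now (5.5) and (5.7) give the last estimate. ∎

**Proposition 7.2.** *The $1$–form $\dot p\mapsto\langle e(A(p)),\partial_{\dot p}A(p)\rangle$ is the differential of a function $W_t$. If $p$ is a critical point of $W_t$, then $A(p)$ is a $G_2$–instanton and $\xi=0$. Moreover,*
$$t^{-k}dW_t=d\Phi+O(\ell^2t).$$

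*Proof.* **Step 1: exactness.** The Chern–Simons functional of $A(p)$ relative to $\tilde A(s)$ is a well-defined function of $p$. Its differential differs from our $1$–form by
$$\langle e(\tilde A),\dot A\rangle=\int\langle\dot A\wedge F_{\tilde A}\rangle\wedge\psi_t.$$
The integral of $\psi_t$ over $T^3$ is a closed $1$–form on the simply connected set $\{r<5\}\subset X_j$, hence equals $df_j$. By Stokes' theorem, the expression above is the differential of a linear combination of the gauge invariant functions $\int_{X_j}f_j\langle F_{\tilde A}\wedge F_{\tilde A}\rangle$.

**Step 2: critical points.** Write $e=e(A)$. By (5.3), $|A-\tilde A|\lesssim t/w$. Hence (5.6) holds for $d_A$ as well, and $\|w\,d_A^*h\|\lesssim t\|h\|$. Since $d_A^*e=0$,
$$\|d_A\xi\|^2=\langle d_A^*h,\xi\rangle\lesssim t\|h\|\|d_A\xi\|.$$
Thus $\|d_A\xi\|\lesssim t\|h\|$ and $\|h\|\lesssim\|e\|$.

Write $h=t\lambda\dot a+\chi V$ and let $\dot p=(\dot a,V)$, so that $t|\dot p|\lesssim\|h\|$. The variation of $A_j$ along $V$ is $V+d_{A_j}\gamma$ with $|\gamma|\lesssim t^2w^{-2}|\dot p|$. Consequently
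$$\|\partial_{\dot p}A_p-h-d_A(\chi\gamma)\|\lesssim t^2|\dot p|.$$
Define the $1$–form $\eta$ by $\eta(\dot p):=\langle e,\partial_{\dot p}A_p\rangle$. Then $\|e\|^2=\langle e,h\rangle=\eta(\dot p)+O(t\|e\|^2)$. Using also the bound on $\underline b'$, we obtain
$$\|e\|\lesssim t^{-1}|\eta|,\qquad|dW_t-\eta|\lesssim\ell t^2\|e\|\lesssim\ell t|\eta|.\tag{7.2}$$
So $dW_t=0$ forces $\eta=0$, $e=0$ and $\xi=0$.

**Step 3: the leading term.** Apply Proposition 4.2 to $c=t\lambda a+b$, where $|b|\lesssim\ell t^2/w$. The error in (4.3) is $O(t^3)$, and that in (4.4) is $O(\ell^2t^{k+1})$. For $k=3$ we obtain
$$\eta(\dot a,\dot s)=t^3\langle\kappa(a)+J,\dot a\rangle+t^3\langle\dot J,a\rangle+O(\ell^2t^4).$$

For $k=4$ we obtain $\eta(\dot s)=t^2\langle\dot J,b\rangle+O(\ell^2t^5)$. In particular, $\|e\|\lesssim t^3$ by (7.2). Now (4.3) with $\alpha=L_\theta^{-1}\dot J$ gives
$$\langle\dot J,b\rangle=-t^2\langle J,L_\theta^{-1}\dot J\rangle+O(t^3).$$
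In both cases (7.2) completes the proof. ∎

*Proof of Theorem 1.1.* Since $C$ is stable, $W_t$ has critical points $p_t$ whose distance from $C$ tends to zero. The connections $A_t:=A(p_t)$ are $G_2$–instantons, and they converge as asserted by (5.3).

Suppose now that $H^0=0$ and that $C$ is a non-degenerate critical point. We claim that the derivative $e'$ of $e(A(p))$ at $p_t$ is non-zero along every unit vector $p'$.

By Proposition 7.1, (5.3) and (5.1),
$$|b'|\lesssim\ell t^2w^{-2},\qquad\|b'^h/w\|_{L^2(r\le2)}\lesssim\ell t^2.$$
If $k=3$, then $|c|\lesssim\ell t$. If $k=4$, then $c=b$ satisfies (6.1) with $\varepsilon=t^{1/2}$, so Proposition 6.2 gives $|c^h|\lesssim t^2+|u|$ with $\|u/w\|\lesssim t^3$. In both cases (4.5) is $O(\ell^2t^{k+1})$, and $\int t^2w^{-3}|c'|\lesssim\ell t^3$. If $e'=0$, differentiating the instances of (4.3) and (4.4) used in Step 3 therefore gives $\operatorname{Hess}\Phi(p',\cdot)=O(\ell^2t)$. This is impossible for small $t$, which proves the claim.

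At $p_t$ we have $h'=e'+d_A\xi'\in\mathcal H^1$, and the two summands are orthogonal. So $p'\mapsto h'$ is injective, and by a dimension count it is onto $\mathcal H^1$.

Let $\beta$ be a $1$–form with $d_A\beta\wedge\psi_t=0$ and $d_A^*\beta=0$. Integration by parts shows that $\beta$ is orthogonal to every $h'$, hence to $\mathcal H$. The equations for $\beta$ are a negligible perturbation of $L\beta=0$, so $\beta=0$ by (5.7). By (5.6), $A$ has no non-zero parallel sections. Thus the deformation complex of $A_t$ has no cohomology in degrees $0$ and $1$; that is, $A_t$ is acyclic. ∎

## 8 Examples and counterexamples with $G=\mathrm{SO}(3)$

The two examples below prove Theorem 1.4. Let $e_1,e_2,e_3$ be the standard basis of $\mathfrak{so}(3)$, and let $R_i$ be the rotation by $\pi$ about $e_i$. The scale of $Y_0$ does not affect the criteria, so we use $T^7=\mathbb R^7/\mathbb Z^7$ with
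$$\phi_0=dx^{123}+dx^{145}+dx^{167}+dx^{246}-dx^{257}-dx^{347}-dx^{356}.$$

Let $X$ be an Eguchi–Hanson space with exceptional sphere $\Sigma$, and consider framed instantons with monodromy $R_i$. Their moments lie in $\mathbb R^3\otimes e_i$. The reducible ones, $A^n$, are indexed by their odd degree $n$ on $\Sigma$. By [W1, Theorem 5.11 and Proposition 5.15],
$$\frac1{8\pi^2}\int|F_{A^n}|^2=\frac{n^2}2,\qquad\dim\ker\delta_{A^n}=n^2-1.$$
By (4.1), the moment is found by integrating the cut-off curvature against the Kähler forms. Thus $A^n$ has moment $n\zeta\otimes e_i$, where $\zeta$ is a universal non-zero multiple of the period vector $(\int_\Sigma\omega_l)_l$. Every non-zero $\zeta$ occurs for some $X$.

**Proposition 8.1.** *The critical points of any non-zero linear function of the moment are precisely the $A^n$, and they are non-degenerate.*

*Proof.* By Proposition 3.2, such a function is a Hamiltonian for the circle action generated by $e_i$. It is critical exactly where $\tilde e_i$ is parallel, that is, at the $A^n$. There the linearised action on $\ker\delta_{A^n}$ is $\operatorname{ad}\tilde e_i$. This is invertible because $X$ has no non-zero $L^2$ harmonic $1$–forms. ∎

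**Example 8.2.** Let $\Gamma\cong\mathbb Z_2^3$ be generated by
$$\begin{aligned}\alpha(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\ \beta(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\ \gamma(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).\end{aligned}$$
Each generator contributes four singular tori, with $G_j=\mathbb Z_2$ and $H_j$ trivial. The resolution is simply connected and has holonomy $G_2$ [J, Section 12.2].

Let $\theta$ be given by $(\alpha,\beta,\gamma)\mapsto(R_1,R_2,R_3)$. Then $H^0=0$, $M_\theta=\prod_{j=1}^{12}M_j$, and $H^1$ consists of the forms
$$a=x\,dx^3\otimes e_1+y\,dx^5\otimes e_2+z\,dx^6\otimes e_3.$$
Let $(m_1,m_2,m_3)$ be the coordinates of $\Pi J(s)$. Each $m_i$ is a sum of non-zero linear functions of the four moments with monodromy $R_i$. Up to a positive factor,
$$\Phi=-xyz+m_1(s)x+m_2(s)y+m_3(s)z.$$

*If $m_1m_2m_3\ne0$, then $s$ glues if and only if all $A_j$ are reducible and $m_1m_2m_3>0$.*

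Indeed, suppose that $s$ glues. Theorem 1.2 gives $y_nz_n\to m_1$, $z_nx_n\to m_2$ and $x_ny_n\to m_3$. Hence $m_1m_2m_3>0$, and a subsequence of $(a_n)$ converges to a point with $xyz\ne0$. Then $dm_i=0$ for all $i$, and by Proposition 8.1 every $A_j$ is reducible. Conversely, under these conditions $\Phi$ has a critical point over $s$. Its Hessian is block diagonal with non-degenerate blocks, so Theorem 1.1 yields acyclic $G_2$–instantons.

For $A_j=A^{n_j}$ the $m_i$ are linear in $n=(n_1,\dots,n_{12})$. Choose the $\zeta_j$ so that the four coefficients of each $m_i$ are linearly independent over $\mathbb Q$. Then for *every* tuple of odd integers exactly one of $n$ and $-n$ glues. In particular, for each such tuple and all small $t$ there is an acyclic $G_2$–instanton with
$$p_1=-\tfrac12\sum_jn_j^2\,\mathrm{PD}[S_j].$$
This proves part (3) of Theorem 1.4. Exactly half of the $2^{12}$ infinitesimally rigid choices $n_j=\pm1$ fail to glue, which proves part (1).

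**Example 8.3.** Keep $\alpha$ and $\beta$, and replace $\frac12-x_5$ by $-x_5$ in $\gamma$. Adjoin the translations $\sigma_2$ by $(0,\frac12,0,\frac12,0,0,0)$ and $\sigma_3$ by $(\frac12,0,0,0,\frac12,\frac12,0)$. This gives the orbifold of [W1, Example 9.1]. Its resolutions have finite fundamental group, hence holonomy $G_2$. The singular set consists of:

- a torus $S_1$, coming from $\alpha$;
- two components $S_2,S_3$, coming from $\beta$, with $H_j$ generated by $\sigma_3\alpha$;
- four components coming from $\gamma$.

Define $\theta$ by
$$\alpha,\beta,\sigma_2\mapsto R_1,\qquad\sigma_3\mapsto R_2,\qquad\gamma\mapsto1.$$
The translations have no common fixed vector in $\mathfrak{so}(3)$, so $\theta$ is acyclic.

For $j=2,3$ choose $X_j$ with $\zeta_j$ proportional to $dx^4$. The involution $\sigma_3\alpha$ reverses the corresponding Kähler form and lifts to $X_j$. It reverses both $dx^4$ and $e_1$, so it preserves the moments of $A^{\pm1}$ and therefore fixes these two points of $M_j$. Take $A_2,A_3\in\{A^{\pm1}\}$, with signs such that on the tori $\{x_2=x_7=0,\ x_3\in\{0,\frac12\},\ x_6=\frac14\}$ the moment is a positive multiple of $dx^4\otimes e_1$. Use the product connection on the last four components, and let $A_1\in M_1$ be arbitrary.

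Write $J=J_1+J'$, where $J_1$ comes from $S_1$. On $T^7$ the form $J_1$ depends only on $x_4,\dots,x_7$ and is a combination of $dx^1,dx^2,dx^3$. Hence $L_\theta^{-1}J_1=\operatorname{curl}\Delta^{-1}J_1$ is a combination of $dx^4,\dots,dx^7$, and so is orthogonal to $J_1$. Therefore
$$\Phi=\text{const}-\langle J_1,L_\theta^{-1}J'\rangle,$$
an affine function of $\mu_1$. We show that its linear part is non-zero.

We may replace $J'$ by its average over $x_1,x_2,x_3$, which has the form $g(x_6,x_7)\,dx^4\otimes e_1$. Invariance under $\alpha$ shows that $g$ is odd in $x_6$. Invariance under $\sigma_2$ and $\gamma$ shows that $g$ is non-negative, and not identically zero, on $\{0<x_6<\frac12\}$. The function $U=\Delta^{-1}g$ vanishes on the boundary of this strip, so Hopf's lemma gives $\partial_6U(0,0)>0$. The form
$$\operatorname{curl}(U\,dx^4)=-\partial_6U\,dx^2+\partial_7U\,dx^3$$
is harmonic on the tube around $S_1$. By the mean value property, $\langle J_1,L_\theta^{-1}J'\rangle$ is $\operatorname{vol}(S_1)$ times the pairing of $\mu_1$ with the value of $\operatorname{curl}(U\,dx^4)\otimes e_1$ on $S_1$. This value is non-zero.

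By Proposition 8.1 and Theorems 1.1 and 1.2, *these data glue if and only if $A_1$ is reducible*. The component of $M_1$ containing $A^3$ has dimension $8$, and its reducible points are isolated. This proves part (2) of Theorem 1.4.
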